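\documentclass[reqno,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assump}[theorem]{Assumption}
\newtheorem{nrem}[theorem]{Notational Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\hp}{\widehat{\mathbb P}}
\newcommand{\caL}{\mathcal L}
\newcommand{\caN}{\mathcal N}
\newcommand{\caE}{\mathcal E}
\newcommand{\caB}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
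\title{The Detection Phase Diagram of Spiked Wigner Matrices\\ with Arbitrary Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the detection problem for a rank-one spiked Wigner matrix for every noise distribution, every signal-to-noise ratio, and every centered i.i.d.\ or normalized prior with a finite fourth moment. If one of two Fisher-type informations of the noise is infinite, reliable detection is always possible. Otherwise, the threshold is the reconstruction threshold of the prior divided by the Fisher information, and the log likelihood ratio (LR) is asymptotically normal everywhere below it. We also decide the problem at the threshold itself. When it lies strictly below the spectral threshold, reliable detection is impossible there, but contiguity holds in only one direction. Under additional assumptions, we prove that the critical log-LR is still asymptotically normal under the null, with its mean shifted by $-\log 2$.
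\end{abstract}

\section{Introduction}

Suppose that we observe a symmetric $N\times N$ matrix and must decide whether it is pure noise $W$ or has the form
\[
Y=W+\sqrt{\omega/N}\,xx^T .
\]
Here $W$ has independent entries on and above the diagonal, the spike $x$ is drawn from a known prior with $|x|^2\approx N$, and $\omega>0$ is the signal-to-noise ratio (SNR). The best possible error is determined by the law of the likelihood ratio $\caL$.

Chung, Lee, and Lee \cite{CLL} found this law for the Rademacher prior. Assuming a smooth, positive, symmetric noise density with all moments, they proved that $\log\caL\Rightarrow\caN(-\rho,2\rho)$ under the null when $\omega F<1$. Here $F$ is the Fisher information of the noise and $\rho$ is given in \eqref{eq:rho}. Choo, Han, and Lee \cite[Theorem 2.10]{CHL} extended the result, for the same class of noise, to symmetric priors with all moments, in the range of $\omega$ where a second moment condition holds.

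That condition is not sharp in general. For Gaussian noise and bounded i.i.d.\ priors, El Alaoui, Krzakala, and Jordan \cite{EKJ} proved that asymptotic normality holds below the \emph{reconstruction threshold} $\lambda_c\le1$ of the prior, and that reliable detection is possible above it. Whether this threshold is universal is left open in \cite[Section 2.3]{CHL}. None of these theorems covers the threshold itself.

In this paper we show that the threshold is universal, remove all assumptions on the noise, and treat every SNR, including the critical one.

\subsection{Main contribution on the phase diagram}

For centered priors with a finite fourth moment, Theorem \ref{thm:main} gives the following.
\begin{itemize}
\item (Regularity) A subcritical phase exists if and only if the two quantities $G$ and $F_d$ that appear in $\rho$ are finite.
\item (Asymptotic normality) In that case, $\log\caL\Rightarrow\caN(-\rho,2\rho)$ if and only if $\omega F<\lambda_c$.
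\item (Reliable detection) In that case, the optimal error tends to $0$ if and only if $\omega F>\lambda_c$ or $\omega F\ge1$.
\end{itemize}

The proof does not expand the LR. We replace the noise channel by an asymptotically equivalent one with bounded likelihoods, and then split the second moment of the LR according to the overlap of two spikes. Small overlaps contribute $e^{2\rho}$, which is exactly the amount explained by finitely many explicit statistics as their number grows. Large overlaps can be discarded whenever the spike cannot be estimated. We obtain this last property from the replica formula, which we prove with an error $O(\sqrt N)$. This precision is what makes the critical point accessible.

\subsection{Main contribution on the critical point}

When $\omega F=\lambda_c<1$, the null is contiguous to the alternative, but not conversely. Theorem \ref{thm:crit} identifies the lost mass for symmetric noise and bounded i.i.d.\ priors that satisfy a uniqueness condition. The LR converges to \emph{one half} of the log-normal variable predicted by the subcritical formula. The reason is that, under the alternative, the vectors correlated with the spike contribute about $e^{\sqrt N X}$ to the LR, with $X$ asymptotically a centered Gaussian. This contribution is negligible with probability $1/2$ and dominant otherwise. To our knowledge, the results at the critical point are new even for Gaussian noise.

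\subsection{Related works}

Cycle expansions of the free energy go back to \cite{ALR}. Lemma \ref{lem:L2} is a form of small subgraph conditioning \cite{Janson}, which was applied to spiked matrices in \cite{BM}. Second moment bounds for non-Gaussian noise appear in \cite{Perry}. The idea of truncating a second moment by the concentration of the overlap was used for sparse factor graphs in \cite{CO}.

The replica formula was proved in \cite{Barbier,LM,EK}, and its independence of the noise channel is due to \cite{LKZ,KXZ} under smoothness assumptions. Our upper bound follows \cite{EK} in slicing by the overlap with the spike, but treats all slices in a single Gaussian comparison. The variational definition of $F$ is due to Huber \cite{Huber}. Bobkov \cite{Bobkov} studied $G$ and showed that $G<\infty$ implies $F<\infty$.

The factor $1/2$ has a counterpart in the critical random energy model \cite{BKL}, which was recently connected to a different detection problem in \cite{NPW}. The two-replica bound in Section \ref{sec:crit} adapts the Guerra--Talagrand method for proving chaos; see \cite{Chen}.

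\subsection{Organization of the paper}

Section \ref{sec:results} contains the definitions and the results, and Section \ref{sec:ex} gives examples. Section \ref{sec:proof} proves the main theorem from an entropy estimate, which is established in Section \ref{sec:entropy}. Section \ref{sec:crit} derives the critical law, and Section \ref{sec:concl} lists what remains open. Three auxiliary lemmas are proved in the Appendix.

\section{Main results}\label{sec:results}

\subsection{Definition of the model}

\begin{defn}[Noise]
Let $\mu$ and $\mu_d$ be arbitrary probability measures on $\R$. The entries $W_e$, $e=(i,j)$ with $i\le j$, are independent, with law $\mu$ if $i<j$ and law $\mu_d$ if $i=j$.
\end{defn}

\begin{assump}[Prior]\label{ass}
The law $\pi$ has mean $0$, variance $1$, and a finite fourth moment. The vector $x\sim\Pi:=\pi^{\otimes N}$ is independent of $W$, and
\[
Y_{ij}=W_{ij}+\theta_{ij}(x),\qquad \theta_{ij}(x):=\sqrt{\omega/N}\;n(x)\,x_ix_j .
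\]
Either $n\equiv1$ (the \emph{i.i.d.\ prior}), or $n(x)=N/|x|^2$ with $n(0)=0$ (the \emph{normalized prior}).
\end{assump}

The normalized Gaussian prior is the spherical prior. The data matrix of \cite{CLL} is $Y/\sqrt N$. We write $\p_\omega$ for the law of $Y$, and $\caL$ for the density of its absolutely continuous part with respect to $\p_0$. The minimal sum of the Type-I and Type-II errors is $\err(\omega)=\E_0\min(\caL,1)$. Recall that $\p_\omega$ is contiguous to $\p_0$ if $\p_0(A_N)\to0$ implies $\p_\omega(A_N)\to0$.

Let $C_b^\infty$ be the class of functions that are bounded together with all their derivatives. Set
\begin{equation}\label{eq:I}
I_k(\nu):=\sup\Big\{\Big(\int f^{(k)}\dd\nu\Big)^2: f\in C_b^\infty,\ \int f^2\dd\nu\le1\Big\},
\end{equation}
and $F:=I_1(\mu)$, $G:=I_2(\mu)$, $F_d:=I_1(\mu_d)$. We call the noise \emph{regular} if $G<\infty$ and $F_d<\infty$. Regular noise has densities $p$ and $p_d$, and $F=\int (p')^2/p<\infty$, $G=\int (p'')^2/p$, $F_d=\int (p_d')^2/p_d$; see Appendix \ref{app:noise}.

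Let $\xi\sim\pi$, and let $g$ be an independent standard Gaussian. Let $\psi(r)$ be the relative entropy of the law of $\sqrt r\,\xi+g$ with respect to the law of $g$. Define
\begin{equation}\label{eq:lc}
\phi(\lambda):=\sup_{r\ge0}\Big(\psi(r)-\frac{r^2}{4\lambda}\Big),\qquad
\lambda_c:=\inf_{r>0}\frac{r^2}{4\psi(r)} .
\end{equation}
Thus $\phi(\lambda)=0$ if and only if $\lambda\le\lambda_c$, so $\lambda_c$ is the reconstruction threshold of \cite{EKJ}.

\begin{lemma}\label{lem:psi}
We have $0<\lambda_c\le1$. If $\lambda_c<1$, the infimum in \eqref{eq:lc} is attained at some $r_*\in(0,\infty)$.
\end{lemma}

The proof is in Appendix \ref{app:noise}.

\subsection{The phase diagram}

For regular noise and $\omega F<1$, put
\begin{equation}\label{eq:rho}
\rho:=-\frac14\Big(\log(1-\omega F)+\omega(F-2F_d)+\frac{\omega^2}{4}(2F^2-G)\Big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\mu$ and $\mu_d$ be arbitrary, let $\omega>0$, and suppose that Assumption \ref{ass} holds.
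\begin{enumerate}
\item[(i)] If the noise is regular and $\omega F<\lambda_c$, then $\log\caL\Rightarrow\caN(-\rho,2\rho)$ under $\p_0$ and $\log\caL\Rightarrow\caN(\rho,2\rho)$ under $\p_\omega$. The two laws are mutually contiguous.
\item[(ii)] If the noise is regular and $\omega F=\lambda_c<1$, then $\p_0$ is contiguous to $\p_\omega$, but $\p_\omega$ is not contiguous to $\p_0$. In particular, $\liminf\err(\omega)>0$, and the null limit in (i) fails.
\item[(iii)] In all other cases, $\err(\omega)\to0$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor}
In case (i), $\err(\omega)\to\erfc(\sqrt\rho/2)$. For every $\epsilon>0$, some test using polynomially many arithmetic operations and entrywise function evaluations has limiting error at most $\erfc(\sqrt\rho/2)+\epsilon$.
\end{cor}

\begin{rem}
The constant $\rho$ does not depend on the prior, even if the prior or the noise is asymmetric. For Gaussian noise with the diagonal included, the remark after Theorem 2 in the arXiv version of \cite{EKJ} has an extra term involving $\E\xi^3$. Proposition \ref{prop:small} shows that such a term does not occur.
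\end{rem}

\begin{rem}[The fourth moment is nearly necessary]
Suppose that $\pi$ has mean $0$ and variance $1$, but $u^4\p(|\xi|>u)/\log u\to\infty$. For the i.i.d.\ prior, we then have $\err(\omega)\to0$ for every $\omega>0$ and every noise.

To see this, take a $\mu$-centered $f\in C_b^\infty$ with $\int f''\dd\mu=1$, and let $Q_i=\sum_{j>N/2}f(Y_{ij})$ for $i\le N/2$. Under $\p_0$, Hoeffding's inequality gives $\max_iQ_i\le C\sqrt{N\log N}$ with probability tending to one. Under $\p_\omega$, let $i\le N/2$ maximize $|x_i|$, so that $\sqrt{N\log N}\ll x_i^2\ll N$ in probability. Given $(x_k)_{k\le N/2}$, the summands of $Q_i$ are bounded and i.i.d., with mean $(1+o(1))\omega x_i^2/(2N)$. Hence $Q_i\gg\sqrt{N\log N}$.
\end{rem}

\subsection{The critical point}

\begin{theorem}\label{thm:crit}
In case (ii) of Theorem \ref{thm:main}, suppose also that $\mu$ is symmetric, that the prior is i.i.d.\ with bounded support, and that the minimizer $r_*$ in \eqref{eq:lc} is unique. Then, under $\p_0$,
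\[
\log\caL\Rightarrow\caN(-\rho-\log2,\;2\rho).
\]
Consequently,
\[
\err(\omega)\to\frac12\erfc\Big(\frac{\rho+\log2}{2\sqrt\rho}\Big)+\frac14\erfc\Big(\frac{\rho-\log2}{2\sqrt\rho}\Big).
\]
\end{theorem}

\section{Examples}\label{sec:ex}

\paragraph{Heavy-tailed and rough noise.}
Standard Cauchy noise has no mean, but it is regular, with $F=F_d=1/2$ and $G=1$. Its threshold is $\omega=2\lambda_c$. Laplace noise has all moments and $F<\infty$, but $p''$ has an atom, so $G=\infty$. Reliable detection is then possible for every $\omega>0$.

\paragraph{Sparse Rademacher prior.}
Let $\xi=\pm\epsilon^{-1/2}$ with probability $\epsilon/2$ each, and $\xi=0$ otherwise. Put $h=\epsilon\log(1/\epsilon)$. The entropy of $\xi$ is $(1+o(1))h$, where $o(1)$ in this example refers to $\epsilon\to0$. We check that $\lambda_c=(4+o(1))h$, as in \cite{BMR}, and that $r_*$ is unique for small $\epsilon$. Thus Theorem \ref{thm:crit} applies.

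Let $r=ah$ with $a>2$, and fix $a'\in(2,a)$. Thresholding $\sqrt r\xi+g$ at $\pm\sqrt{a'\log(1/\epsilon)}$ recovers $\xi$ with error probability $O(\epsilon^{1+c})$, for some $c>0$. The mutual information of this channel is $r/2-\psi(r)$. Fano's inequality and the monotonicity of $\psi$ therefore give $\psi(ah)/h\to(a/2-1)_+$, locally uniformly in $a\ge0$.

For $r\ge10h$ we have $r^2/(4\psi(r))\ge r/2\ge5h$. For $r\le h/2$, the $\chi^2$ bound gives $\psi(r)\le\epsilon^2(\cosh(r/\epsilon)-1)\le r^2\epsilon^{-1/2}$. Hence $\lambda_c=(4+o(1))h$, and all minimizers lie in $[3h,5h]$. On this interval, the identity $2\psi''(r)=\E[\Var(\xi\,|\sqrt r\xi+g)^2]$ of \cite{GWSV} and the error bound above give $2\psi''=O(\epsilon^{c-1})<1/\lambda_c$. So $\psi(r)-r^2/(4\lambda_c)$ is strictly concave there, and $r_*$ is unique.

For comparison, the theorem of \cite{CHL} covers $\omega F<\omega_c$, provided that $\exp(\omega_c(x\cdot x')^2/(2N))$ has bounded expectation when the independent spikes $x,x'$ are restricted to a set of probability $1-o_N(1)$. The pairs $x=x'$ alone force $\omega_c$ to be at most twice the entropy of $\xi$. For this prior, that condition therefore covers at most about half of the subcritical range.

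\section{Proof of main theorem}\label{sec:proof}

\begin{nrem}
We write $\lambda=\omega F$ and $R(x,\sigma)=x\cdot\sigma/N$. Constants $C,c>0$ do not depend on $N$. The letter $g$ always denotes a standard Gaussian independent of everything else. In this section, the SNR of the model may be any sequence $\omega_N\to\omega>0$.
\end{nrem}

Let $M_4(A)=\E[\xi^4;|\xi|>A]$. Let $\Omega_N$ be the set of $x\in\R^N$ such that
\[
\max_i|x_i|\le\epsilon_NN^{1/4},\qquad \Big|\frac{|x|^2}N-1\Big|\le\epsilon_N,\qquad
\frac1N\sum_ix_i^4\one_{|x_i|>A}\le M_4(A)+\epsilon_N
\]
for all integers $0\le A\le1/\epsilon_N$. We let $\epsilon_N\to0$ so slowly that $\Pi(\Omega_N)\to1$. Uniformly on $\Omega_N$,
\begin{equation}\label{eq:good}
n(x)\to1,\qquad\max_e|\theta_e|\to0,\qquad\sum_{i<j}\theta_{ij}^4+\sum_i\theta_{ii}^2\le C .
\end{equation}

\subsection{Truncation of LR}

Let $\nu_\theta$ be the translate of $\nu$ by $\theta$, and let $d_H$ be the Hellinger distance. In the next lemma, $\epsilon(\theta)$ is a bounded function that tends to $0$ as $\theta\to0$, and $f$ ranges over $C_b^\infty$.

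\begin{lemma}\label{lem:noise}
(a) If $I_1(\nu)<\infty$, there is $s_\nu\in L^2(\nu)$ with $\int f'\dd\nu=\int fs_\nu\dd\nu$ and $\|s_\nu\|_2^2=I_1(\nu)$. There are $\nu$-centered functions $v^\nu_\theta$, $\theta\in\R$, with $|v_\theta^\nu|\le1/2$ and
\[
\|v^\nu_\theta-\theta s_\nu\|_2+d_H\big((1+v^\nu_\theta)\nu,\nu_\theta\big)\le|\theta|\epsilon(\theta).
\]
(b) If $G<\infty$, then $F<\infty$ and $s:=s_\mu\in L^4(\mu)$. There is $t\in L^2(\mu)$ with $\int f''\dd\mu=\int ft\,\dd\mu$ and $\|t\|_2^2=G$. There are $\mu$-centered functions $v_\theta$, $\theta\in\R$, with $|v_\theta|\le1/2$, $\|v_\theta\|_4\le C|\theta|$, and
\[
\|v_\theta-\theta s-\tfrac{\theta^2}2t\|_{4/3}\le|\theta|^3\epsilon(\theta),\qquad
\|v_\theta-\theta s-\tfrac{\theta^2}2t\|_2+d_H\big((1+v_\theta)\mu,\mu_\theta\big)\le\theta^2\epsilon(\theta).
\]
\end{lemma}

The proof is in Appendix \ref{app:noise}. For regular noise, define the \emph{truncated model} by
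\[
L_x:=\prod_{i<j}\big(1+v_{\theta_{ij}(x)}(Y_{ij})\big)\prod_i\big(1+v^{\mu_d}_{\theta_{ii}(x)}(Y_{ii})\big),\qquad
L:=\int L_x\,\dd\Pi(x),\qquad \dd\hp:=L_x\,\dd\Pi\,\dd\p_0 .
\]
The squared Hellinger distance is subadditive over products. By \eqref{eq:good}, $\hp$ is therefore within $o(1)$, in total variation, of the true law of $(x,Y)$. In particular,
\begin{equation}\label{eq:L1}
\E_0|\caL-L|\to0 .
\end{equation}

\begin{lemma}\label{lem:contig}
For regular noise, changing the SNR by $O(N^{-1/2})$, or passing between the i.i.d.\ and the normalized prior, gives mutually contiguous laws of $(x,Y)$.
\end{lemma}

\begin{proof}
Given $x$, the two laws of $Y$ differ by a shift $(d_e)$. Since $\sqrt N(n(x)-1)$ is tight, $\sum_e d_e^2$ is tight and $\max_e|d_e|\to0$ in probability. Apply Lemma \ref{lem:noise}(a) to $\mu$ and $\mu_d$. It shows that each conditional law is within $o(1)$, in total variation, of a law whose density with respect to the other has second moment at most $\exp(C\sum_e d_e^2)$. The Cauchy--Schwarz inequality gives contiguity.
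\end{proof}

\subsection{Cycle statistics}

Let the noise be arbitrary. Take $f_1,f_2,f_3\in C_b^\infty$, centered and of variance at most $1$, where $f_1$ is integrated against $\mu_d$ and $f_2,f_3$ against $\mu$. Define
\[
T_1=\frac1{\sqrt N}\sum_if_1(Y_{ii}),\qquad T_2=\frac{\sqrt2}N\sum_{i<j}f_2(Y_{ij}),\qquad
T_k=\sqrt{\frac{2k}{N^k}}\sum_{\gamma}\prod_{e\in\gamma}f_3(Y_e)\quad(k\ge3),
\]
where $\gamma$ runs over the simple cycles of length $k$ on $\{1,\dots,N\}$. Set
\[
m_1=\sqrt\omega\int f_1'\dd\mu_d,\qquad m_2=\frac\omega{\sqrt8}\int f_2''\dd\mu,\qquad
m_k=\frac1{\sqrt{2k}}\Big(\sqrt\omega\int f_3'\dd\mu\Big)^k .
\]
For fixed $K$, let $m^2=\sum_{k\le K}m_k^2$, assume $m>0$, and put $T=m^{-1}\sum_{k\le K}m_kT_k$. We call $T$ \emph{standard} if all three variances equal $1$. By \eqref{eq:I}, the supremum of $m^2$ over all choices is
\begin{equation}\label{eq:supm}
\omega F_d+\frac{\omega^2G}8+\sum_{k\ge3}\frac{\lambda^k}{2k}.
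\end{equation}
For regular noise and $\lambda<1$, this equals $2\rho$ and is approached by standard statistics. In all other cases it is infinite.

We use two couplings of $Y$ with a matrix $U\sim\p_0$ that is independent of $x$. In the \emph{additive coupling}, $Y$ is the true data and $U=W$. In the \emph{maximal coupling}, which is defined for regular noise, $(x,Y)\sim\hp$. Given $x$, the pairs $(U_e,Y_e)$ are then independent and maximally coupled, so that $Y_e\ne U_e$ with probability at most $C|\theta_e|$.

\begin{lemma}\label{lem:cycle}
The variable $T(U)$ has mean $0$ and variance at most $1$. If $T$ is standard, then $T(U)\Rightarrow\caN(0,1)$. In either coupling, $T(Y)-T(U)\to m$ in probability.
\end{lemma}

The proof is in Appendix \ref{app:cycle}.

\begin{lemma}\label{lem:L2}
Let the noise be regular, $\lambda<1$, and $\alpha>0$. Suppose that $\Lambda=\Lambda_N(Y)$ satisfies
\[
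\limsup\E_0\Lambda^2\le\alpha^2e^{2\rho},\qquad \E_0[\Lambda\,h(T)]\to\alpha\,\E h(g+m)
\]
for every standard $T$ and every bounded continuous $h$. Then $\Lambda\Rightarrow\alpha e^{\sqrt{2\rho}\,g-\rho}$ under $\p_0$.
\end{lemma}

\begin{proof}
Take $h(z)=\min(e^{mz-m^2/2},B)$. Then
\[
\limsup\E_0(\Lambda-\alpha h(T))^2\le\alpha^2\big(e^{2\rho}-2\E h(g+m)+\E h(g)^2\big).
\]
As $B\to\infty$, the right side tends to $\alpha^2(e^{2\rho}-e^{m^2})$, which can be made arbitrarily small by \eqref{eq:supm}. Since $h(T)\Rightarrow h(g)$, the claim follows.
\end{proof}

\subsection{Small overlaps}

\begin{prop}\label{prop:small}
Let the noise be regular and $\lambda<1$. For every sufficiently small $\delta>0$, the variables
\[
w_N(x,x'):=\one\{x,x'\in\Omega_N,\ |R(x,x')|\le\delta\}\,\E_0[L_xL_{x'}]
\]
are uniformly integrable under $\Pi\otimes\Pi$. Moreover, $w_N-\exp(c_0+\lambda NR(x,x')^2/2)\to0$ in probability, where $c_0=-\lambda/2+\omega F_d+\omega^2(G-2F^2)/8$. In particular, $\E w_N\to e^{c_0}(1-\lambda)^{-1/2}=e^{2\rho}$.
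\end{prop}

\begin{proof}
Let $\kappa=\int st\,\dd\mu$. In Lemma \ref{lem:noise}(b), pair the $L^{4/3}$ bound with $s\in L^4$, and the $L^2$ bound with $t\in L^2$. As $\theta,\theta'\to0$, this gives
\begin{equation}\label{eq:kernel}
\int v_\theta v_{\theta'}\dd\mu=F\theta\theta'+\frac\kappa2\theta\theta'(\theta+\theta')+\frac G4\theta^2\theta'^2+o(\theta^4+\theta'^4).
\end{equation}
The logarithm of one plus this quantity has the same expansion, with $G-2F^2$ in place of $G$. The corresponding logarithm for a diagonal entry is $F_d\theta\theta'+o(\theta^2+\theta'^2)$.

Put $S=\sum x_ix_i'$, $S_1=\sum x_ix_i'^2$, $S_2=\sum x_i^2x_i'$, and $Q=N^{-1}\sum x_i^2x_i'^2$. On $\Omega_N^2$ we have $Q\le C$, $\sum x_i^4x_i'^4=o(N^2)$, and $\sum(x_i^2x_i'^4+x_i^4x_i'^2)=o(N^{3/2})$. Summing over the entries and using \eqref{eq:good}, we get, uniformly on $\Omega_N^2$,
\[
\log\E_0[L_xL_{x'}]=(\lambda+o(1))\frac{S^2}{2N}+\Big(\omega F_d-\frac\lambda2\Big)Q+\frac{\omega^2(G-2F^2)}8Q^2+O\Big(\frac{S_1^2+S_2^2}{N^{3/2}}\Big)+o(1).
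\]
We have $Q\to1$ in probability, $S/\sqrt N\Rightarrow\caN(0,1)$, and $\E S_1^2=\E S_2^2=O(N)$. This proves the convergence in probability.

For uniform integrability we use the inequality $e^{u-u^2/2}\le1+u+u^2/2$, valid for all real $u$. With $u=\beta x_ix_i'^2$, it gives
\[
\E[e^{\beta S_1};\Omega_N^2]\le\exp\big(\beta^2\,o(N^{3/2})\big)\qquad(\beta\in\R).
\]
Hence $\E[\exp(BS_1^2/N^{3/2});\Omega_N^2]=O(1)$ for each fixed $B$, and likewise for $S_2$.

Next, fix $\lambda<\lambda'<1$ and $\eta>0$ with $\lambda'(e^\eta+\eta)<1$. Let $y_i=x_ix_i'$ and $E_i=\{\max(|x_i|,|x_i'|)>A\}$. For a large integer $A$, the Cauchy--Schwarz inequality gives $\sum y_i^2\one_{E_i}\le\eta N$ on $\Omega_N^2$. For $|\beta|\le\eta/A^2$, the inequality above on $E_i$ and Taylor's formula off $E_i$ give
\[
\E\exp\big(\beta y_i-\beta^2y_i^2\one_{E_i}/2\big)\le1+e^\eta\beta^2/2 .
\]
For $\delta\le\eta/A^2$, the Chernoff bound now yields
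\begin{equation}\label{eq:tail}
\p\big(|S|>u\sqrt N,\ \Omega_N^2\big)\le2\exp\Big(-\frac{u^2}{2(e^\eta+\eta)}\Big),\qquad0\le u\le\delta\sqrt N .
\end{equation}
Thus $\E[e^{\lambda'S^2/(2N)};\Omega_N^2,|S|\le\delta N]=O(1)$. By H\"older's inequality, $w_N$ is bounded in $L^{1+c}$ for some $c>0$.
\end{proof}

\subsection{Large overlaps}

Let $J$ be an $N\times N$ matrix of i.i.d.\ standard Gaussians. We call $\sqrt{\epsilon/(2N)}\,xx^T+J$ the \emph{Gaussian observation of strength $\epsilon$}. Let $D_N(\omega,\epsilon)$ be the relative entropy, with respect to pure noise, of the pair consisting of the truncated data $Y$ and this observation of the same spike.

\begin{prop}\label{prop:entropy}
For regular noise and the i.i.d.\ prior,
\[
|D_N(\omega,\epsilon)-N\phi(\omega F+\epsilon)|\le C\sqrt N,\qquad\Var_{\hp}(\log L)\le CN,
\]
locally uniformly in $\omega>0$ and $\epsilon\ge0$.
\end{prop}

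The proof is in Section \ref{sec:entropy}.

\begin{cor}\label{cor:overlap}
Let the noise be regular, and suppose that $\sqrt N(\lambda_c-\omega_NF)\to\infty$. Let $(x,Y)\sim\hp$, and let $x'$ be a sample from the posterior given $Y$. Then $R(x,x')\to0$ in probability, for either prior.
\end{cor}

\begin{proof}
Consider first the i.i.d.\ prior, and put $\epsilon=\lambda_c-\omega_NF$. A law with mean $a$ has relative entropy at least $|a|^2/2$ with respect to the standard Gaussian law. Since $\phi(\lambda_c)=0$, the chain rule gives
\[
\frac\epsilon{4N}\,\E\big\|\E[xx^T|Y]\big\|_{\mathrm F}^2\le D_N(\omega_N,\epsilon)\le C\sqrt N .
\]
Hence every randomized estimator $\hat x(Y)$ with $|\hat x|^2\le2N$ satisfies $\E R(x,\hat x)^2\le C(\epsilon\sqrt N)^{-1/2}\to0$. By Lemma \ref{lem:contig}, $R(x,\hat x)\to0$ in probability for the normalized prior as well. Now take $\hat x=x'\one_{|x'|^2\le2N}$.
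\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Part (i).} We prove the statement for any sequence $\omega_N\to\omega$ such that
\begin{equation}\label{eq:seq}
\omega F<1,\qquad\sqrt N(\lambda_c-\omega_NF)\to\infty .
\end{equation}
Fix $\delta$ as in Proposition \ref{prop:small}. Let $A_N$ be the set of pairs $(x,Y)$ such that $x\in\Omega_N$ and
\[
\int\one\{x'\in\Omega_N,\ |R(x,x')|\le\delta\}\,L_{x'}\,\dd\Pi(x')\ge(1-\eta_N)L .
\]
By Corollary \ref{cor:overlap}, $\hp(A_N)\to1$ if $\eta_N\to0$ slowly enough. Put $\Lambda=\int L_x\one_{A_N}\dd\Pi(x)$. Then $0\le\Lambda\le L$ and $\E_0(L-\Lambda)\to0$. The definition of $A_N$ gives
\[
\E_0\Lambda^2\le\E_0[\Lambda L]\le(1-\eta_N)^{-1}\E w_N\to e^{2\rho}.
\]
By Lemma \ref{lem:cycle}, we also have $\E_0[\Lambda h(T)]=\E_{\hp}h(T)+o(1)\to\E h(g+m)$. Lemma \ref{lem:L2} and \eqref{eq:L1} give the limit under $\p_0$. Mutual contiguity and the limit under the alternative follow from Le Cam's first and third lemmas \cite[Chapter 6]{vdV}.

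The test that rejects when $T>m/2$, with $T$ standard, has limiting error $\erfc(m/\sqrt8)$. Letting $m^2$ approach $2\rho$ proves Corollary \ref{cor}.

\emph{Part (iii).} If the noise is not regular or $\lambda\ge1$, then $m$ can be made arbitrarily large. By Lemma \ref{lem:cycle} in the additive coupling and Chebyshev's inequality, the test $T>m/2$ has limiting error $O(m^{-2})$.

Now let the noise be regular and $\lambda>\lambda_c$. Let $A_N=\{\log L>\sqrt N\}$, where $L$ is built from the i.i.d.\ prior. Markov's inequality gives $\p_0(A_N)\le e^{-\sqrt N}$. Since $\E_{\hp}\log L=D_N(\omega,0)$ and $\phi(\lambda)>0$, Proposition \ref{prop:entropy} gives $\hp(A_N)\to1$. By Lemma \ref{lem:contig}, the same test works for the normalized prior.

\emph{Part (ii).} Suppose that $\p_\omega(A_N)\to0$. By Lemma \ref{lem:contig}, $\p_{\omega-K/\sqrt N}(A_N)\to0$ for each fixed $K$. The same then holds for some $K=K_N\to\infty$ with $K_N=o(\sqrt N)$. This sequence of SNRs satisfies \eqref{eq:seq}, so part (i) gives $\p_0(A_N)\to0$.

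For the other direction, let $\omega_N=\omega+K/\sqrt N$. Taking $r=r_*$ in \eqref{eq:lc} gives $N\phi(\omega_NF)\ge cK\sqrt N$ for large $N$. Build $L$ from the i.i.d.\ prior at SNR $\omega_N$, and let $A_N=\{\log L>\sqrt N\}$. For a large fixed $K$, Proposition \ref{prop:entropy} gives $\hp(A_N)\ge1/2$. By Lemma \ref{lem:contig}, $\p_\omega(A_N)\not\to0$ for either prior, whereas $\p_0(A_N)\to0$. The last assertions of (ii) follow from the definition of contiguity and Le Cam's first lemma. \qed

\section{Estimates on the relative entropy}\label{sec:entropy}

In this section we prove Proposition \ref{prop:entropy}. The prior is i.i.d.\ throughout.

For a centered Gaussian variable $X$, write $\caE(X)=\exp(X-\Var X/2)$. We use \emph{Kahane's inequality} \cite{Kahane}. Let $X$ and $X'$ be centered Gaussian fields on a finite measure space, linear in finitely many Gaussians with bounded coefficients. If $\E X(\sigma)X(\sigma')\le\E X'(\sigma)X'(\sigma')$ for all $\sigma,\sigma'$, then
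\begin{equation}\label{eq:kahane}
\E\Phi\Big(\int\caE(X)\,\dd\nu\Big)\le\E\Phi\Big(\int\caE(X')\,\dd\nu\Big)
\end{equation}
for every convex $\Phi$ with at most polynomial growth at $0$ and $\infty$. The inequality is reversed for concave $\Phi$.

\subsection{Gaussian model}

Let $\lambda>0$ and $H(\sigma)=\sqrt{\lambda/(2N)}\,\sigma^TJ\sigma$, so that $\E H(\sigma)H(\sigma')=\lambda NR(\sigma,\sigma')^2/2$. When the spike is $x$, the LR of the Gaussian observation of strength $\lambda$ is
\[
L^{\rm G}=\int L^{\rm G}_\sigma\,\dd\Pi(\sigma),\qquad L_\sigma^{\rm G}:=\caE(H(\sigma))\,e^{\lambda NR(x,\sigma)^2/2}.
\]
We claim that its relative entropy $D^{\rm G}(\lambda)=\E\log L^{\rm G}$ satisfies, locally uniformly in $\lambda$,
\begin{equation}\label{eq:DG}
N\phi(\lambda)\le D^{\rm G}(\lambda)\le N\phi(\lambda)+C\sqrt N .
\end{equation}
Both bounds rest on the elementary inequality
\begin{equation}\label{eq:amgm}
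r\,|\sigma\cdot\sigma'|\le\frac{\lambda(\sigma\cdot\sigma')^2}{2N}+\frac{Nr^2}{2\lambda}.
\end{equation}

For the lower bound, let $z$ be a standard Gaussian vector. Apply \eqref{eq:kahane} with $\Phi(u)=u\log u$, $X=\sqrt r\,z\cdot\sigma$, $X'=H(\sigma)+r\sqrt{N/(2\lambda)}\,g$, and $\nu$ the restriction of $\Pi$ to a ball. Let the radius tend to infinity, using monotone convergence for $\Phi_+$ and bounded convergence for $\Phi_-$. The result is $N\psi(r)\le D^{\rm G}(\lambda)+Nr^2/(4\lambda)$, as required.

For the upper bound, let $B$ be a Brownian motion in $\R^N$ and $y(r)=rx+B(r)$, where $x\sim\Pi$. For $r\ge0$, define
\[
S_{\pm r}=\sum_i\log\int e^{\pm\xi y_i(r)-r\xi^2/2}\dd\pi(\xi),\qquad\Delta_r=S_r-N\psi(r),\qquad\Theta=\sup_{r\ge0}(S_{-r}-S_r).
\]
The variables $e^{S_{\pm r}}$ are the densities of the laws of $\pm y$ on $[0,r]$ with respect to the Wiener measure. Hence $e^{S_{-r}-S_r}$ is a martingale of mean one, and $\p(\Theta>u)\le e^{-u}$.

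Let $\hat\xi_i(r)=\E[x_i|y_i(r)]$. By It\^o's formula, the $i$th summand of $S_r$ equals $\int_0^r\hat\xi_i\,\dd\tilde B_i+\frac12\int_0^r\hat\xi_i^2$, where $\tilde B_i=y_i-\int\hat\xi_i$ is a Brownian motion. The summands are independent, and $\E\hat\xi_i^4\le\E\xi^4$. Doob's inequality and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:Delta}
\psi'(r)=\tfrac12\E\hat\xi_1(r)^2,\qquad\E\sup_{a\le r\le a+\eta}|\Delta_r-\Delta_a|^2\le CN(\eta+\eta^2).
\end{equation}

Fix $A\ge2$, and let $\caB=\{\sigma:|\sigma|^2\le AN\}$. Let $b(\sigma)$ be $\lambda R(x,\sigma)$, rounded toward zero to the grid $N^{-1/2}\mathbb Z$. For an even, locally bounded function $u$, set
\begin{align*}
\tilde Z_u&=\int_\caB L_\sigma^{\rm G}\exp\Big(\sqrt{N/(2\lambda)}\,|b(\sigma)|\,g+Nu(b(\sigma))\Big)\dd\Pi(\sigma),\\
\Xi_u&=C\log N+\Theta+\sup_{0\le r\le A\lambda}\Big[\Delta_r+N\Big(\psi(r)-\frac{r^2}{4\lambda}+u(r)\Big)\Big].
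\end{align*}

\begin{lemma}\label{lem:upper}
Let $\Phi(z)=\log z$, or $\Phi(z)=1-e^{-az}$ with $a>0$. Then $\E[\Phi(\tilde Z_u)|x]\le\E[\Phi(e^{\Xi_u})|x]$ for $x\in\caB$.
\end{lemma}

\begin{proof}
Write $b=b(\sigma)$, and consider the fields
\[
X(\sigma)=\sgn(b)\,\sigma\cdot B(|b|),\qquad X'(\sigma)=H(\sigma)+\sqrt{N/(2\lambda)}\,|b|\,g .
\]
Their covariances are ordered as in \eqref{eq:kahane}, by \eqref{eq:amgm} with $r=\min(|b(\sigma)|,|b(\sigma')|)$. Since $|\lambda R(x,\sigma)-b|\le N^{-1/2}$, we have
\[
\frac{\lambda N}2R(x,\sigma)^2\le b\,x\cdot\sigma-\frac{Nb^2}{2\lambda}+\frac1{2\lambda}.
\]
Thus $\tilde Z_u\le\int\caE(X')\dd\nu$, where $\dd\nu=\one_\caB\exp\big(\frac1{2\lambda}+b\,x\cdot\sigma-\frac{Nb^2}{4\lambda}+Nu(b)\big)\dd\Pi$. As $\Phi$ is concave and increasing, \eqref{eq:kahane} allows us to replace $X'$ by $X$. Split the resulting integral according to the $O(\sqrt N)$ values of $b$, and extend each piece to $\R^N$. This gives
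\[
\int\caE(X)\,\dd\nu\le e^{1/(2\lambda)}\sum_b\exp\Big(S_b-\frac{Nb^2}{4\lambda}+Nu(b)\Big)\le e^{\Xi_u}.\qedhere
\]
\end{proof}

By Jensen's inequality, removing the term containing $g$ can only decrease $\E[\log\tilde Z_u|x]$. Write $\Pi$ as the mixture of its conditional laws on $\caB$ and $\caB^c$. By the convexity of the relative entropy, Lemma \ref{lem:upper}, and $\Xi_0\ge0$,
\[
D^{\rm G}(\lambda)\le\E\,\Xi_0-\Pi(\caB)\log\Pi(\caB)+\frac\lambda{4N}\E[|x|^4;x\notin\caB].
\]
The last term is at most $\lambda\Var(|x|^2)/N=O(1)$. By \eqref{eq:Delta}, $\E\,\Xi_0\le N\phi(\lambda)+C\sqrt N$. This proves \eqref{eq:DG}.

\subsection{Replacement of the noise}

Let $\nu$ be a probability measure on $\R$ with mean $\bar\theta$, and put $M=\int|\theta|^3\dd\nu$. The function $v=\int v_\theta\dd\nu$ satisfies $\|v\|_3\le C\int|\theta|\dd\nu$ and $\|v-\bar\theta s\|_2\le C\int\theta^2\dd\nu$. Since $(1+v)\log(1+v)=v+v^2/2+O(|v|^3)$ for $v\ge-1$, we get
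\begin{equation}\label{eq:one}
\KL\big((1+v)\mu\,\|\,\mu\big)=F\bar\theta^2/2+O(M).
\end{equation}

The Gaussian channel $\theta+g$ satisfies the same estimate, with $F=1$. Indeed, $\bar\theta^2/2$ is always a lower bound. If $\nu$ is supported in $[-1,1]$, the preceding argument applies to the functions $e^{\theta y-\theta^2/2}-1$. For general $\nu$, split it at $|\theta|=1$ and use convexity. The outer part has mass at most $M$ and contributes at most $M/2$. The conditional mean $\bar\theta_0$ of the inner part satisfies $|\bar\theta_0|\le1$ and $|\bar\theta-\bar\theta_0|\le2M$, so $\bar\theta_0^2\le\bar\theta^2+4M$.

We now replace the entries of $Y$, one at a time, by $\vartheta_e(x)+g_e$. Here the $g_e$ are independent standard Gaussians, and
\begin{equation}\label{eq:vartheta}
\vartheta_{ij}=\sqrt F\,\theta_{ij}\quad(i<j),\qquad\vartheta_{ii}=\sqrt{F/2}\,\theta_{ii}.
\end{equation}
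At each step, use the chain rule, and let $\nu$ be the posterior law of $\theta_e$ given all the other observations. By \eqref{eq:one} and its Gaussian version, an off-diagonal replacement changes the relative entropy by $O(\E|\theta_e|^3)=O(N^{-3/2})$. By convexity, a diagonal replacement changes it by $O(\E\theta_e^2)=O(N^{-1})$.

The new entries form a sufficient statistic for the Gaussian observation of strength $\omega F$, and the strengths of independent Gaussian observations add. Therefore $|D_N(\omega,\epsilon)-D^{\rm G}(\omega F+\epsilon)|\le C\sqrt N$. Together with \eqref{eq:DG}, this proves the first part of Proposition \ref{prop:entropy}.

\subsection{Variance of the log-LR}

Under $\hp$, realize $Y_e$ as a function of $\theta_e(x)$ and an independent uniform variable. Let the $i$th block consist of $x_i$ and the uniform variables of the entries $(j,i)$, $j\le i$. Let $L^{(i)}$ be the LR of the data without row and column $i$. It does not depend on the $i$th block, so the Efron--Stein inequality gives
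\[
\Var_{\hp}(\log L)\le\sum_i\E_{\hp}\log^2(L/L^{(i)}).
\]
Let $V$ be the product of the factors of $L_x$ that involve the index $i$, and let $\dd\mathbb Q=V^{-1}\dd\hp$. Then $L/L^{(i)}=\E_{\mathbb Q}[V|Y]$. The function $u(\log_+u)^2$ is convex, and $u\log^2u\le1$ on $[0,1]$. Hence the $i$th term is at most $1+\E_{\hp}\log^2V$.

Given $x$, $\log V$ is a sum of independent terms. The diagonal term is bounded. The term of an entry $(i,j)$ with $j\ne i$ has mean and second moment $O(\theta_{ij}^2)$. Since $\E(\sum_{j\ne i}\theta_{ij}^2)^2\le\omega^2(\E\xi^4)^2$, we obtain $\E_{\hp}\log^2V\le C$. This completes the proof of Proposition \ref{prop:entropy}. \qed

\section{Fluctuation at the critical point}\label{sec:crit}

We now prove Theorem \ref{thm:crit}, so $\lambda=\lambda_c<1$. Put $q=r_*/\lambda$. The function
\[
\Gamma(R):=\lambda R^2/4-\psi(\lambda|R|)
\]
is nonnegative and locally Lipschitz, and it vanishes exactly at $0$ and $\pm q$. By \eqref{eq:Delta}, the condition $\Gamma'(q)=0$ reads $\E\hat\xi_1(r_*)^2=q$. We choose $A$ so that $\caB$ contains the support of $\Pi$.

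Fix a small $\delta\in(0,q)$. We isolate the vectors correlated with the spike by setting
\begin{gather*}
\dd\Pi_x(\sigma)=e^{-N(\delta-|R(x,\sigma)|)_+}\dd\Pi(\sigma),\qquad Z=\int L_\sigma^{\rm G}\,\dd\Pi_x(\sigma),\\
X(x,Y)=\frac1{\sqrt N}\log\int L_\sigma\,\dd\Pi_x(\sigma),\qquad X^{\rm G}(x,J)=\frac1{\sqrt N}\log Z .
\end{gather*}

\subsection{Gaussian noise}

\begin{prop}\label{prop:gauss}
There is $\tau>0$ such that $\E[\chi(X^{\rm G})\,|\,J]\to\E\chi(\tau g)$ in $L^2$ for every $\chi\in C_b^\infty$.
\end{prop}

\begin{proof}
Let $\langle\cdot\rangle_x$ be the Gibbs measure of $Z$. For a fixed Lipschitz function $u$, Gaussian concentration in $J$ and bounded differences in $x$ show that $\log\int L_\sigma^{\rm G}e^{Nu(R(x,\sigma))}\dd\Pi$ has sub-Gaussian fluctuations of scale $\sqrt N$. We refer to this as concentration.

\emph{Step 1: the mean.} Let $Z(\lambda')$ be $Z$ at strength $\lambda'$, and let $f_N(\lambda')=N^{-1}\E\log Z(\lambda')$. Put $\lambda_K=\lambda+K/\sqrt N$ and $X_K=N^{-1/2}\log Z(\lambda_K)$.

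At strength $\lambda_K$ we have $L^{\rm G}\le Z+Z^\circ$, where $Z^\circ$ is the contribution of $|R(x,\sigma)|\le\delta$ to $L^{\rm G}$. For a bounded prior and small $\delta$, the bound \eqref{eq:tail} holds without $\Omega_N$, so $\E Z^\circ\le C$. Since $\log L^{\rm G}\le\log(1+Z^\circ)+(\log Z)_+$, the lower bound in \eqref{eq:DG} gives $\E(X_K)_+\ge Kq^2/4-o(1)$. As $\Var X_K\le C$, it follows for large $K$ that $\E X_K\ge Kq^2/8$. Then $\E(X_K)_-\le\Var X_K/(4\E X_K)\le C/K$, and hence
\begin{equation}\label{eq:XK}
\E X_K\ge Kq^2/4-C/K-o(1).
\end{equation}

Gaussian integration by parts gives $|f_N'|\le C$ near $\lambda$. The exponent in $Z(\lambda')$ is a quadratic polynomial in $\sqrt{\lambda'}$ with leading coefficient $O(N)$, so also $f_N''\ge-C$. As $h\downarrow0$, the maximizers in the definition of $\phi(\lambda+h)$ can accumulate only at $0$ or $r_*$. Therefore $\phi(\lambda+h)\le hq^2/4+o(h)$.

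For $\lambda'\in[\lambda,\lambda_K]$, we have $f_N(\lambda')\ge-o(1)$ by \eqref{eq:XK}. Also $f_N(\lambda+h)\le\phi(\lambda+h)+o(1)$ by \eqref{eq:DG}. Thus
\[
f_N'(\lambda')\le\phi(\lambda+h)/h+Ch+o(1).
\]
Letting $h\downarrow0$, we find $f_N'\le q^2/4+o(1)$ on $[\lambda,\lambda_K]$. Now \eqref{eq:XK} gives $\E X^{\rm G}\ge-C/K-o(1)$, so $\liminf\E X^{\rm G}\ge0$. By \eqref{eq:DG} and concentration, both $X^{\rm G}$ and $N^{-1/2}\log L^{\rm G}$ are bounded in $L^2$.

\emph{Step 2: the overlaps.} Lemma \ref{lem:upper} with $u(b)=\Gamma(b/\lambda)$ gives
\[
\E\log\int L_\sigma^{\rm G}e^{N\Gamma(R(x,\sigma))}\dd\Pi(\sigma)\le C\sqrt N .
\]
Fix a neighborhood of $\{0,\pm q\}$. By concentration, the posterior probability that $R(x,\sigma)$ lies outside it has exponentially small expectation. The same holds for the overlap $R(\sigma^1,\sigma^2)$ of two posterior samples, because $(\sigma^1,\sigma^2)$ has the same law as $(x,\sigma)$.

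The density of $\langle\cdot\rangle_x$ with respect to the posterior is $(L^{\rm G}/Z)e^{-N(\delta-|R(x,\sigma)|)_+}$, and $N^{-1}\log(L^{\rm G}/Z)\to0$ in probability. For samples from $\langle\cdot\rangle_x$, we conclude that
\begin{equation}\label{eq:overlaps}
|R(x,\sigma)|\to q,\qquad(|R(\sigma^1,\sigma^2)|-q)_+\to0\qquad\text{in probability.}
\end{equation}

\emph{Step 3: the law.} Take $u(b)=-\frac\delta2\one_{|b|\le\lambda\delta/4}$, so that $\dd\Pi_x\le e^{Nu(b(\sigma))}\dd\Pi$ for large $N$. Put $\tau_0=r_*/\sqrt{2\lambda}$. By Jensen's inequality and \eqref{eq:overlaps},
\[
N^{-1/2}\log\tilde Z_u\ge X^{\rm G}+\tau_0g-o_\p(1).
\]
The function $\psi(r)-r^2/(4\lambda)+u(r)$ is nonpositive, vanishes at $r_*$, and is bounded away from zero outside any neighborhood of $r_*$. By \eqref{eq:Delta} and the central limit theorem,
\[
N^{-1/2}\Xi_u=N^{-1/2}\Delta_{r_*}+o_\p(1)\Rightarrow\caN(0,\tau_1^2)
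\]
for some $\tau_1\ge0$.

Let $X_\infty$ be a subsequential limit in law of $X^{\rm G}$. Apply Lemma \ref{lem:upper} with $\Phi(z)=1-\exp(-ze^{-a\sqrt N})$ for each $a\in\R$. It shows that $X_\infty+\tau_0g$ is stochastically dominated by $\caN(0,\tau_1^2)$. By Step 1, its mean is nonnegative, so the two laws are equal. Dividing the characteristic functions, we get $X^{\rm G}\Rightarrow\caN(0,\tau^2)$ with $\tau^2=\tau_1^2-\tau_0^2$.

Replacing $J$ by $J+xx^T/N$ gives a contiguous law of $(x,J)$, since the shift has bounded norm. By Jensen's inequality, this replacement increases $X^{\rm G}$ by at least $\sqrt{\lambda/2}\,\langle R(x,\sigma)^2\rangle_x$, which tends to $\sqrt{\lambda/2}\,q^2$. So $X^{\rm G}$ cannot tend to $0$ in probability, and $\tau>0$.

\emph{Step 4: two spikes.} Let $x'$ be an independent copy of $x$. With the same $J$, draw $\sigma$ from $\langle\cdot\rangle_x$ and $\sigma'$ from $\langle\cdot\rangle_{x'}$. We claim that $R(\sigma,\sigma')\to0$ in probability.

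The Cauchy--Schwarz inequality for tensor powers gives
\[
\langle R(\sigma,\sigma')^{2k}\rangle^2\le\langle R(\sigma^1,\sigma^2)^{2k}\rangle_x\,\langle R(\sigma^1,\sigma^2)^{2k}\rangle_{x'}
\]
for every $k$. By \eqref{eq:overlaps}, it follows that $(|R(\sigma,\sigma')|-q)_+\to0$. Fix two signs and a number $a$ with $0<|a|\le q$. Let $\mathcal D$ be the set of pairs for which $R(x,\sigma)$, $R(x',\sigma')$, and $R(\sigma,\sigma')$ are within $\epsilon$ of $\pm q$, $\pm q$, and $a$, respectively. Let $Z(\mathcal D)$ be the contribution of $\mathcal D$ to the product of the two partition functions. By compactness and Step 1, it suffices to show that, for small $\epsilon$, we have $Z(\mathcal D)\le e^{-cN}$ with probability tending to one.

Suppose first that both signs are positive. Let $(z_i,z_i')$ be i.i.d.\ centered Gaussian pairs with variances $r_*=\lambda q$ and covariance $\lambda a$. Compare the fields
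\[
z\cdot\sigma+z'\cdot\sigma'\qquad\text{and}\qquad H(\sigma)+H(\sigma')+\sqrt{\lambda N(q^2+a^2)}\,g .
\]
The covariance of the second minus that of the first is $\lambda N/2$ times a sum of four squares, two of the form $(R-q)^2$ and two of the form $(R-a)^2$. On $\mathcal D$, up to $O(\epsilon N)$, the two variances are
\[
r_*(|\sigma|^2+|\sigma'|^2)+2\lambda Na^2\qquad\text{and}\qquad\Var H(\sigma)+\Var H(\sigma')+\lambda N(q^2+2a^2).
\]
On $\mathcal D$ we also have $\lambda NR(x,\sigma)^2/2=r_*x\cdot\sigma-\lambda Nq^2/2+O(\epsilon N)$, and likewise for $\sigma'$. Put $y=r_*x+z$ and $y'=r_*x'+z'$. Given $x$ and $x'$, inequality \eqref{eq:kahane} for the logarithm yields
\begin{equation}\label{eq:two}
\E\log Z(\mathcal D)\le\E\log\int_{\mathcal D}e^{y\cdot\sigma+y'\cdot\sigma'-r_*(|\sigma|^2+|\sigma'|^2)/2}\,\dd\Pi\,\dd\Pi-\frac{\lambda Nq^2}2+O(\epsilon N).
\end{equation}

Without the restriction to $\mathcal D$, the first term on the right is $2N\psi(r_*)+o_\p(N)=\lambda Nq^2/2+o_\p(N)$. The restriction adds the logarithm of the probability of $\mathcal D$ under a product measure. Under this measure, $\sigma_i$ has mean $\mathfrak m(y_i)$, where $\mathfrak m$ is the posterior mean function of the scalar channel, and similarly for $\sigma_i'$. The mean of $R(\sigma,\sigma')$ therefore converges in probability to
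\[
a':=\E[\bar{\mathfrak m}(z_1)\bar{\mathfrak m}(z_1')],\qquad\bar{\mathfrak m}(z):=\int\mathfrak m(r_*\xi+z)\,\dd\pi(\xi).
\]
We have $\E\bar{\mathfrak m}(z_1)=0$. Since $\mathfrak m$ is strictly increasing, we also have $\E\bar{\mathfrak m}(z_1)^2<\E\mathfrak m(y_1)^2=q$. The correlation of $z_1$ and $z_1'$ is $a/q$, so the Hermite expansion gives $|a'|<|a|$. By Hoeffding's inequality, the restriction costs at least $cN$, with $c$ independent of small $\epsilon$. For small $\epsilon$, the right side of \eqref{eq:two} is thus at most $-cN/2$ with probability tending to one. Gaussian concentration, given $x$ and $x'$, gives the required bound on $Z(\mathcal D)$.

If a sign is negative, replace $\sigma$ by $-\sigma$, or $\sigma'$ by $-\sigma'$. This leaves $H$ unchanged and reflects the corresponding copy of $\Pi$ in \eqref{eq:two}. If $\pi$ is symmetric, we are back in the previous case. Otherwise, the corresponding term $\psi(r_*)$ decreases by the relative entropy of the law of $y_1$ with respect to the law of $-y_1$. This is positive, so the bound on $Z(\mathcal D)$ holds again. The claim is proved.

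\emph{Step 5: conditioning on $J$.} We have $\nabla_JX^{\rm G}=\sqrt{\lambda/2}\,\langle\sigma\sigma^T\rangle_x/N$. By the Gaussian Poincar\'e inequality and Step 4,
\[
\Var\big(\E[\chi(X^{\rm G})|J]\big)\le\frac\lambda2\|\chi'\|_\infty^2\,\E\langle R(\sigma,\sigma')^2\rangle\to0 .
\]
Together with Step 3, this proves the proposition.
\end{proof}

\subsection{General symmetric noise}

Fix $x^1,x^2$ in the support of $\Pi$. Let $U\sim\p_0$. Let $Y^1$ and $Y^2$ be obtained from $U$ by the maximal couplings for the spikes $x^1$ and $x^2$, independently given $U$. Let $Y^{12}$ have the law proportional to $L_{x^1}L_{x^2}\dd\p_0$. Write $X_a^{\rm G}=X^{\rm G}(x^a,J)$ for $a=1,2$.

\begin{lemma}\label{lem:lind}
Let $\Psi\in C_b^\infty(\R^2)$. Uniformly in $x^1$ and $x^2$,
\begin{equation}\label{eq:lind1}
\E\Psi\big(X(x^1,Y^1),X(x^2,Y^2)\big)=\E\Psi(X_1^{\rm G},X_2^{\rm G})+o(1).
\end{equation}
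If $\Psi$ is nonincreasing in each variable, then also
\begin{equation}\label{eq:lind2}
\E\Psi\big(X(x^1,Y^{12}),X(x^2,Y^{12})\big)\le\E\Psi(X_1^{\rm G},X_2^{\rm G})+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Each argument of $\Psi$ has the form $N^{-1/2}\log\int\prod_e(1+V_e^a(\sigma))\dd\Pi_{x^a}(\sigma)$, where the pairs $(V_e^1,V_e^2)$ are independent over $e$. Let $\theta_e^a$ be the signal planted in the $a$th argument. It is $\theta_e(x^a)$ in \eqref{eq:lind1}, and $\theta_e(x^1)+\theta_e(x^2)$ on the left of \eqref{eq:lind2}. With the scaling \eqref{eq:vartheta}, we replace the pairs one at a time by
\[
1+V_e^a(\sigma)=\exp\big(\vartheta_e(\sigma)(g_e+\vartheta_e^a)-\vartheta_e(\sigma)^2/2\big),\qquad a=1,2 .
\]

All signals are $O(N^{-1/2})$. Since $\mu$ is symmetric, $\int st\,\dd\mu=\int s^3\dd\mu=0$. Interpolating the bounds of Lemma \ref{lem:noise}(b) gives $\|v_\theta-\theta s\|_3=o(\theta)$. Hence a product of three functions $v_\theta$ has $\mu$-mean $o(N^{-3/2})$, and a product of four or more has $\mu$-mean $O(N^{-2})$. Using \eqref{eq:kernel}, we find for an off-diagonal entry that
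\begin{gather*}
\E V_e^a(\sigma)=F\theta_e(\sigma)\theta_e^a+o(N^{-3/2}),\qquad
\E V_e^a(\sigma)V_e^a(\sigma')=F\theta_e(\sigma)\theta_e(\sigma')+o(N^{-3/2}),\\
\E V_e^a(\sigma)V_e^a(\sigma')V_e^a(\sigma'')=o(N^{-3/2}),\qquad\E V_e^a(\sigma)^4=O(N^{-2}),\\
\E V_e^1(\sigma)V_e^2(\sigma')=F\theta_e(\sigma)\theta_e(\sigma')+o(N^{-1}).
\end{gather*}
In the setting of \eqref{eq:lind1}, the last line follows from the fourth moment bound, because $Y_e^1=Y_e^2=U_e$ with probability $1-O(N^{-1/2})$. Direct calculation shows that the Gaussian factors satisfy the same five estimates.

Inserting the entry $e$ adds $N^{-1/2}\log(1+\langle V_e^a\rangle)$ to the $a$th argument, where the Gibbs average is taken with respect to a measure independent of that entry. Expand $\Psi$ to second order and the logarithm to third order. The remainder of the logarithm has expected size $O(N^{-2})$, because the factors are bounded below by $1/2$ or, in the Gaussian case, by $e^{-C(1+|g_e|)}$. By the estimates above, each off-diagonal replacement changes $\E\Psi$ by $o(N^{-2})$. For a diagonal entry, the mean and the second moment of $V_e^a$ are $O(N^{-1})$, so the change is $O(N^{-3/2})$. The total change is $o(1)$.

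This proves \eqref{eq:lind1}. In \eqref{eq:lind2}, the Gaussian exponent of the $a$th argument contains the additional term $\lambda NR(x^{3-a},\sigma)^2/2\ge0$. Dropping it can only increase $\Psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Fix $\eta>0$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-2\eta]$ and to $0$ on $[-\eta,\infty)$. Set
\[
\alpha=\E\chi(\tau g),\qquad\Lambda=\int_{\Omega_N}L_x\,\chi(X(x,Y))\,\dd\Pi(x).
\]
We verify the two hypotheses of Lemma \ref{lem:L2}.

Average \eqref{eq:lind1} over independent $x^1,x^2\sim\Pi$, with $\Psi=\chi\otimes1$ and with $\Psi=\chi\otimes\chi$. By Proposition \ref{prop:gauss}, we get $\E[\chi(X(x,Y))|U]\to\alpha$ in $L^2$ in the maximal coupling. Lemma \ref{lem:cycle} then gives
\[
\E_0[\Lambda h(T)]=\E\big[\chi(X(x,Y))\,h(T(U)+m)\big]+o(1)\to\alpha\,\E h(g+m).
\]

Next, if $\chi(X(x,Y))>0$, then $\int_{|R(x,x')|>\delta}L_{x'}\dd\Pi(x')\le e^{-\eta\sqrt N}$. So the pairs with $|R(x,x')|>\delta$ contribute at most $e^{-\eta\sqrt N}$ to $\E_0\Lambda^2$. Applying \eqref{eq:lind2} to the other pairs, we obtain
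\begin{equation}\label{eq:last}
\E_0\Lambda^2\le\E\big[w_N(x^1,x^2)\,\chi(X_1^{\rm G})\chi(X_2^{\rm G})\big]+o(1).
\end{equation}
By Proposition \ref{prop:small}, we may replace $w_N$ by $\bar w(\sqrt NR(x^1,x^2))$, where $\bar w(u)=\min(e^{c_0+\lambda u^2/2},B)$. The limiting error tends to $0$ as $B\to\infty$.

Let $k_{ab}=\bar w(\sqrt NR(x^a,x^b))-\E\bar w(g)$, for independent $x^1,\dots,x^4\sim\Pi$. For any function $f$ with $|f|\le1$, two applications of the Cauchy--Schwarz inequality give
\[
\big|\E[k_{12}f(x^1)f(x^2)]\big|^4\le\E[k_{12}k_{23}k_{34}k_{41}].
\]
The right side tends to $0$, since the four rescaled overlaps converge jointly to independent standard Gaussians. Apply this, given $J$, to $f=\chi(X^{\rm G}(\cdot,J))$. Then \eqref{eq:last} and Proposition \ref{prop:gauss} yield $\limsup\E_0\Lambda^2\le\alpha^2e^{2\rho}$.

Lemma \ref{lem:L2} now gives $\Lambda\Rightarrow\alpha e^{\sqrt{2\rho}\,g-\rho}$. It remains to compare $\Lambda$ with $L$. We have $\Lambda\le L$ and $\p_0(L>e^{\eta\sqrt N})\to0$. Since $e^{\sqrt NX}\le L$,
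\[
\E_0\big[L-\Lambda;\,L\le e^{\eta\sqrt N}\big]\le\Pi(\Omega_N^c)+\hp(-2\eta\le X\le\eta)\to\p(-2\eta\le\tau g\le\eta).
\]
As $\eta\downarrow0$, this bound tends to $0$ and $\alpha\to1/2$, because $\tau>0$. By \eqref{eq:L1}, we conclude that $\caL\Rightarrow\frac12e^{\sqrt{2\rho}\,g-\rho}$. The formula for the error follows from $\err(\omega)=\E_0\min(\caL,1)$. \qed

\section{Conclusion and future works}\label{sec:concl}

Theorem \ref{thm:main} decides both contiguity and reliable detection for every noise law and every SNR, for centered priors with a finite fourth moment. The limiting error is identified in every case except $\omega F=\lambda_c<1$. There we have proved in general that the error stays bounded away from zero, and we have computed its limit under the assumptions of Theorem \ref{thm:crit}.

We have not determined the critical law for asymmetric noise, for unbounded or normalized priors, or when \eqref{eq:lc} has several minimizers. We expect that the factor $1/2$ can change in some of these cases. It would also be natural to apply the truncation of Section \ref{sec:proof} to rectangular matrices and to spikes of higher rank.

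\appendix

\section{Proof of Lemmas \ref{lem:psi} and \ref{lem:noise}}\label{app:noise}

\begin{proof}[Proof of Lemma \ref{lem:psi}]
The function $\psi$ is continuous by \eqref{eq:Delta}, and $\psi(r)\le r/2$ by convexity. Since the Gaussian law maximizes the entropy for a given variance, $\psi(r)\ge(r-\log(1+r))/2$. It remains to show that $\psi(r)\le r^2/4+o(r^2)$ as $r\to0$. The ratio in \eqref{eq:lc} then tends to $1$ at $0$ and to $\infty$ at $\infty$, which gives the lemma.

Split $\pi$ at $|\xi|=r^{-1/2}$ and use convexity. The outer part contributes at most $r^2M_4(r^{-1/2})/2=o(r^2)$. Let $\zeta,\zeta'$ be independent with the conditional law of the inner part. Let $1+v$ be the density of $\sqrt r\zeta+g$ with respect to the law of $g$. Since $\E\zeta=O(r^{3/2})$, dominated convergence gives
\[
\|v\|_2^2=\E e^{r\zeta\zeta'}-1=r^2/2+o(r^2).
\]
The projection of $v$ on $y^2-1$ is $r\E[\zeta^2](y^2-1)/2$, whose squared norm is also $r^2/2+o(r^2)$. Thus $v/r\to(y^2-1)/2$ in $L^2$. Since $0\le(1+v)\log(1+v)-v\le v^2$, uniform integrability shows that the relative entropy of the inner part is $r^2/4+o(r^2)$.
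\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:noise}]
(a) The Riesz representation theorem gives $s_\nu$, and taking $f=1$ shows that it is centered. As distributions, $\nu'=-s_\nu\nu$. Hence $\nu$ has a density $p$, which is absolutely continuous with $p'=-s_\nu p$. Letting $\eta\downarrow0$ in $(\sqrt{p+\eta})'$, we find $(\sqrt p)'=-s_\nu\sqrt p/2\in L^2(\R)$. Therefore
\[
\sqrt{p(\cdot-\theta)}=\sqrt p\,(1+\theta s_\nu/2)+o(\theta)\qquad\text{in }L^2(\R).
\]
Let $v_\theta^\nu$ be $\theta s_\nu\one_{|\theta s_\nu|\le1/4}$ minus its mean. Then $v_\theta^\nu/\theta\to s_\nu$ in $L^2(\nu)$, and so $(\sqrt{1+v_\theta^\nu}-1)/\theta\to s_\nu/2$ in $L^2(\nu)$. This proves (a).

(b) The Riesz representation theorem gives a centered $t$ with $\mu''=t\mu$ and $\|t\|_2^2=G$. Hence $\mu$ has a density $p\in C^1$ with $p''=tp\in L^1$. The derivative $p'$ vanishes at $\pm\infty$ and wherever $p=0$. Put $p_\eta=p+\eta$. Integrating the derivative of $(p')^3/p_\eta^2$, we get
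\[
2\int\frac{(p')^4}{p_\eta^3}=3\int\frac{(p')^2p''}{p_\eta^2}\le3\sqrt G\,\Big(\int\frac{(p')^4}{p_\eta^3}\Big)^{1/2},
\]
where the middle integral is finite. Thus $s=-p'/p$ satisfies $\|s\|_4^4\le9G/4$, and integration by parts gives $F=\|s\|_2^2$. By dominated convergence, the first two derivatives of $\sqrt{p_\eta}$ converge in $L^2(\R)$ to $-s\sqrt p/2$ and $(t/2-s^2/4)\sqrt p$. So $\sqrt p\in H^2(\R)$, and
\begin{equation}\label{eq:H2}
\sqrt{p(\cdot-\theta)}=\sqrt p\,\Big(1+\frac\theta2s+\theta^2\Big(\frac t4-\frac{s^2}8\Big)\Big)+o(\theta^2)\qquad\text{in }L^2(\R).
\end{equation}

Let $w=|s|+|t|^{1/2}\in L^4(\mu)$, $u_\theta=\theta s+\theta^2t/2$, and $E=\{|\theta|w\le1/8\}$. Define $v_\theta$ as $u_\theta\one_E$ minus its mean. On $E$ we have $|u_\theta|\le2|\theta|w\le1/4$. This gives $|v_\theta|\le1/2$, $\|v_\theta\|_4\le C|\theta|$, and $v_\theta/\theta\to s$ in $L^4$.

On $E^c$ we have $|u_\theta|\le9\theta^2w^2$, so both $|u_\theta|^2$ and $|u_\theta|^{4/3}$ are at most $C\theta^4w^4$. Since $\int_{E^c}w^4\dd\mu$ is bounded and tends to $0$ as $\theta\to0$, the two bounds on $v_\theta-u_\theta$ follow.

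Finally, $\sqrt{1+v_\theta}=1+v_\theta/2-v_\theta^2/8+O(|v_\theta|^3)$. In $L^2(\mu)$, we have $v_\theta^2/\theta^2\to s^2$. Since $v_\theta$ is bounded and tends to $0$ in probability, we also have $|v_\theta|^3/\theta^2\to0$ in $L^2(\mu)$. Comparison with \eqref{eq:H2} gives the Hellinger bound.
\end{proof}

\section{Proof of Lemma \ref{lem:cycle}}\label{app:cycle}

The variables $T_k(U)$ are centered and orthogonal, with variances at most $1$. For the central limit theorem, expand a mixed moment as a sum over tuples of loops, edges, and cycles. Up to a constant, a graph with $k$ vertices carries the weight $N^{-k/2}$.

A tuple has nonzero expectation only if each of its edges and loops belongs to at least two of its graphs. Each vertex then belongs to at least two graphs. By counting vertices, only the tuples in which each vertex belongs to exactly two graphs survive in the limit. Two graphs that share such a vertex have the same edges at that vertex, so they coincide by connectedness. The limiting moments are therefore given by Wick's formula. For standard $T$, this gives $(T_k(U))_{k\le K}\Rightarrow\caN(0,I)$.

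For the last assertion, condition on $x\in\Omega_N$, and let $f$ be one of the centered functions $f_k$. In both couplings, $\E(f(Y_e)-f(U_e))^2\to0$ uniformly in $e$, and
\[
\E f(Y_{ij})=\theta_{ij}\int f'\dd\mu+\frac{\theta_{ij}^2}2\int f''\dd\mu+o(\theta_{ij}^2)\quad(i<j),\qquad
\E f(Y_{ii})=\theta_{ii}\int f'\dd\mu_d+o(\theta_{ii}).
\]
These follow from Taylor's formula in the additive coupling, and from Lemma \ref{lem:noise} in the maximal coupling. In probability, we have
\[
N^{-1/2}\sum_i\theta_{ii}\to\sqrt\omega,\qquad N^{-1}\sum_{i<j}\theta_{ij}\to0,\qquad N^{-1}\sum_{i<j}\theta_{ij}^2\to\omega/2 .
\]
Hence $T_k(Y)-T_k(U)\to m_k$ for $k=1,2$.

For $k\ge3$, write $f_3(Y_e)=a_e+\zeta_e$ with $a_e=\E f_3(Y_e)$, and expand the product over each cycle. The terms containing only $a_e$'s sum to $m_k+o(1)$, because $|x|^2/N\to1$ and $\max_ix_i^2=o(N)$. The terms containing only $\zeta_e$'s sum to $T_k(U)+o(1)$ in $L^2$, by the orthogonality of distinct cycles.

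In each remaining term, the $\zeta$-edges form $\ell\ge1$ disjoint paths, with $j$ edges and $j+\ell$ vertices in total. Since $|a_{uv}|\le C|x_ux_v|/\sqrt N$, summing over the other $k-j-\ell$ vertices shows that the coefficient of such a product of $\zeta_e$'s is at most
\[
CN^{-k/2}N^{-(k-j)/2}N^{k-j-\ell}\prod_{v\text{ an endpoint}}|x_v| .
\]
Distinct products are orthogonal. For given $j$ and $\ell$, the squared coefficients sum to at most
\[
CN^{j+\ell}N^{-k}N^{-(k-j)}N^{2(k-j-\ell)}=CN^{-\ell}.
\]
So these terms vanish in $L^2$, and $T_k(Y)-T_k(U)\to m_k$. \qed

\end{document}
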